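\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fu}{\mathfrak u}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Limits of Spheres in Unipotent Orbits]
{Limits of Spheres and of Their Integer Points \\ in Unipotent Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the extent to which Ratner's equidistribution theorem holds for spheres. For every unipotent action of $\R^d$, $d\geq 2$, on a homogeneous space of finite volume, and for every base point, large spheres equidistribute in the orbit closure outside a set of radii of zero density. So do the integer points on almost all spheres, relative to a nilmanifold factor which is trivial for weakly mixing actions. The proportion of exceptional radii can decay arbitrarily slowly. We also characterize, in any nilpotent group with dilations, the analytic submanifolds whose dilates always equidistribute without exceptional radii: they lie in no hyperplane, and their Zariski closure contains the identity.
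\end{abstract}
\maketitle

\section{Introduction}

By theorems of M.~Ratner \cite{R1}, \cite{R2} and N.~Shah \cite{S1}, large balls in any orbit of a unipotent action of $\R^d$ equidistribute in the closure of that orbit. The \emph{spherical equidistribution problem} asks whether the boundaries of these balls do the same. For tori the question goes back to D.~Sullivan and B.~Randol (see \cite{Ran} and the survey \cite{Co}). For unipotent actions it was taken up by A.~Katz \cite{Ka}, who learned it from E.~Lindenstrauss.

Results valid at \emph{every} point have been confined to two settings. On nilmanifolds, B.~Kra, N.~Shah and W.~Sun \cite{KSS} proved that dilates of analytic curves equidistribute, as conjectured by M.~Bj\"orklund and A.~Fish \cite{BF}, and characterized the measures whose dilates equidistribute along a set of density one. For semisimple groups the work concerns horospherical actions. A.~Ubis \cite{Ub} treats submanifolds of small codimension for products of copies of $\SL(2,\R)$. Katz \cite{Ka} considers spheres which are orbits of a compact group normalizing the horospherical group, and obtains rates for annuli of polynomial width when the orbit equidistributes at a polynomial rate. For general measure preserving actions there are theorems at \emph{almost every} point, due to R.~Jones \cite{Jo} and M.~Lacey \cite{La} for spheres, and to A.~Magyar \cite{Mag} for their integer points when $d\geq 5$ (see also \cite{Su}, \cite{BFK}).

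In this paper we solve the problem for the class of all unipotent actions, with no hypothesis on the group, the lattice or the base point. Spheres always equidistribute outside a set of radii of zero density, and no smaller bound on the size of that set holds in general. We prove a similar theorem for the much sparser sets of \emph{integer points} on spheres, in every dimension $d\geq2$. We also find the submanifolds for which no radius ever has to be removed. The criterion is algebraic, and its second condition has no counterpart on nilmanifolds: a sphere satisfies it exactly when it is dilated about one of its own points.

The criterion comes from the linearization method of S.~G.~Dani and G.~Margulis \cite{DM}, as adapted to curves by Shah \cite{S1}, \cite{S2}. Its sufficiency is proved in \S\ref{sec:all}. In \S\ref{sec:density} we deduce the density one theorem by passing to the Cartesian square of the action, a device taken from J.~Chaika and P.~Hubert \cite{CH} and from \cite{KSS}.

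Integer points are the subject of \S\ref{sec:integer}. They are not approximately invariant under any translation, so we use instead the rational rotations which partially permute them. Such rotations underlie Linnik's ergodic method \cite{Li} and the study of angles of lattice points on circles in \cite{KK}, \cite{EH}. We control the resulting correlations by joinings, in the spirit of J.~Bourgain, P.~Sarnak and T.~Ziegler \cite{BSZ}. These joinings need not be products, and we take their limits by the theorem of S.~Mozes and N.~Shah \cite{MS}, as A.~Eskin and H.~Oh \cite{EO} did for Hecke correspondences. Exceptional radii are constructed in \S\ref{sec:escape}. Our arguments give no rates of convergence.

\medskip
Let $U$ be a simply connected nilpotent Lie group whose Lie algebra $\fu=\bigoplus_{w}\fu_w$ is graded by positive real numbers. For $r>0$ let $\rho_r$ be the automorphism of $U$ which acts on $\fu_w$ as multiplication by $r^w$. Polynomials on $U$ are defined in exponential coordinates. A \emph{character} is a continuous homomorphism $\chi:U\to\R$, and it is \emph{homogeneous} if there is a $w$ such that $\chi\circ\rho_r=r^w\chi$ for all $r$. A \emph{hyperplane} is a level set of a non-zero homogeneous character. The main example is $U=\R^d$ with $\rho_r y=ry$, where hyperplanes are the usual affine ones.

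A \emph{unipotent action} of $U$ consists of a connected Lie group $G$, a lattice $\Gamma\subset G$, and a continuous homomorphism $u:U\to G$ such that every $\Ad u(y)$ is unipotent. By Ratner's theorem, for every $x\in X:=G/\Gamma$ the closure of $u(U)x$ is the support of a homogeneous probability measure $\mu_x$. For a Borel probability measure $\nu$ on $U$ we define probability measures $\nu_{r,x}$ on $X$ by
$$
\nu_{r,x}(f):=\int_U f\big(u(\rho_r y)x\big)\,d\nu(y)\,.
$$
We say that $\nu$ is an \emph{analytic measure on $S$} if $S=\phi(\Omega)$ for a real analytic map $\phi:\Omega\to U$, with $\Omega\subset\R^k$ open and connected, and $\nu$ is the image under $\phi$ of an absolutely continuous probability measure.

We begin with convergence along all radii.

\begin{theorem}\label{thm:all}
Let $\nu$ be an analytic measure on $S\subset U$. The following are equivalent:
\begin{enumerate}
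\item for every unipotent action of $U$ and every $x\in X$ we have $\nu_{r,x}\to\mu_x$ in the weak* topology as $r\to+\infty$;
\item $S$ is contained in no hyperplane, and every polynomial which vanishes on $S$ vanishes at the identity.
\end{enumerate}
\end{theorem}

Once a set of radii of zero density may be removed, both the algebraic condition and the regularity of the measure become irrelevant.

\begin{theorem}\label{thm:density}
Let $\nu$ be a Borel probability measure on $U$. The following are equivalent:
\begin{enumerate}
\item for every unipotent action of $U$ and every $x\in X$ there is a set $Z\subset\R^+$ of zero density such that, in the weak* topology,
$$
\lim_{r\to+\infty,\ r\notin Z}\nu_{r,x}=\mu_x\,;
$$
\item $\nu$ gives zero mass to every hyperplane.
\end{enumerate}
\end{theorem}

By stereographic projection, the area on a sphere is an analytic measure. The two theorems therefore give:

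\begin{corollary}\label{cor:spheres}
Let $d\geq 2$ and let $\sigma$ be the normalized area on a sphere $S\subset\R^d$ with arbitrary center. For every unipotent action of $\R^d$ and every $x\in X$ there is a set $Z\subset \R^+$ of zero density such that, for all $f\in C_c(X)$,
$$
\lim_{r\to+\infty,\ r\notin Z}\int_S f\big(u(ry)x\big)\,d\sigma(y)=\int_X f\,d\mu_x\,.
$$
One can take $Z=\emptyset$ for all actions and all points if and only if $0\in S$.
\end{corollary}

We turn to integer points. Let $r_d(N)$ be the number of $n\in\Z^d$ with $|n|^2=N$. We call a set $Z$ of positive integers \emph{negligible} if the corresponding spheres cover a subset of $\Z^d$ of zero density, that is, if
$$
\sum_{N\in Z,\ N\leq T} r_d(N)=o(T^{d/2})\,.
$$
Integers with $r_d(N)=0$ are always placed in $Z$. For $d\geq3$ the other elements of a negligible set have zero natural density (see the end of \S\ref{sec:integer}). For $d=2$ we claim only the weighted statement.

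After replacing $X$ by an orbit closure we may assume that the orbit of $x$ is dense. Let $G^+$ be the subgroup of $G$ generated by all connected Lie subgroups locally isomorphic to $\SL(2,\R)$. The space
$$
X_{\rm nil}:=G/\overline{G^+\Gamma}
$$
is then a compact nilmanifold (Lemma~\ref{lem:nil}). Let $f_{\rm nil}$ denote the average of a function $f$ over the fibers of $X\to X_{\rm nil}$.

\begin{theorem}\label{thm:integer}
Let $d\geq2$ and let $x$ have dense orbit under a unipotent action of $\R^d$. There is a negligible set $Z$ such that, for all $f\in C_c(X)$ and all continuous functions $\psi$ on the unit sphere,
$$
\lim_{N\to+\infty,\ N\notin Z}\ \frac1{r_d(N)}\sum_{|n|^2=N}\psi\Big(\frac n{\sqrt N}\Big)\,(f-f_{\rm nil})\big(u(n)x\big)=0\,.
$$
\end{theorem}

The term $f_{\rm nil}$ cannot be replaced by a constant: the sequence $e^{2\pi i\alpha|n|^2}$ comes from a nilmanifold and is constant on spheres. In the cases of main interest the factor is trivial.

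\begin{corollary}\label{cor:integer}
Let $d\geq 2$. Assume that the action of $\R^d$ on $(X,\mu_x)$ is weakly mixing, or that $G$ is perfect and the orbit of $x$ is dense. There is a negligible set $Z$ such that, for all $f\in C_c(X)$,
$$
\lim_{N\to+\infty,\ N\notin Z}\ \frac1{r_d(N)}\sum_{|n|^2=N}f\big(u(n)x\big)=\int_X f\,d\mu_x\,.
$$
\end{corollary}

Our last result shows that the exceptional sets are really there.

\begin{theorem}\label{thm:escape}
Let $P$ be a polynomial on $U$ which does not vanish at the identity, and let $K\neq\emptyset$ be a compact set of zeros of $P$. There is a unipotent action of $U$ on a space $X=\SL(q,\R)/\SL(q,\Z)$ with the following property. For every function $\varepsilon:\R^+\to(0,1)$ tending to zero at infinity, there are a point $x$ with dense orbit and a sequence $R_j\to+\infty$ such that the sets
$$
\big\{u(\rho_r y)x \,:\, y\in K,\ (1-\varepsilon(R_j))R_j\leq r\leq R_j\big\}
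$$
are eventually disjoint from each compact subset of $X$.
\end{theorem}

For $P(y)=1-|y|^2$, whole annuli of any prescribed width $o(R)$ escape to infinity. Hence no rate of decay holds for the density of $Z$, either in Corollary~\ref{cor:spheres} or in Corollary~\ref{cor:integer}. The action in this example is not horospherical.

\section{Limits of dilates along all radii}\label{sec:all}

This section contains the proof that (2) implies (1) in Theorem~\ref{thm:all}. We first recall three facts about a space $X=G/\Gamma$.

A one-parameter subgroup is called unipotent if it is $\Ad$-unipotent in $G$. Let $\cH$ be the set of closed connected subgroups $H\subset G$ such that $H\Gamma/\Gamma$ is closed, carries an $H$-invariant probability measure $\mu_H$, and the unipotent one-parameter subgroups in $H$ generate a group which is ergodic for $\mu_H$. For $H\in\cH$ fix a non-zero vector $p_H$ in the top exterior power of its Lie algebra. The group $G$ acts on $\bigwedge\fg$ by the adjoint representation.

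\begin{itemize}
\item[(F1)] (Ratner \cite{R1}, \cite{R2}.) The set $\cH$ is countable. Let $W$ be generated by unipotent one-parameter subgroups. For every $g\in G$ there is $H\in\cH$ such that $W\subset gHg^{-1}$, $\overline{Wg\Gamma}=gH\Gamma$, and $g\mu_H$ is $W$-ergodic. Every ergodic $W$-invariant probability measure arises in this way.
\item[(F2)] (\cite{DM}, Theorem 3.4.) For $H\in\cH$ the set $\Gamma p_H$ is closed and discrete.
\item[(F3)] (See \cite{BQ}, Lemma 6.1.) Let $\fr$ be the largest amenable ideal of $\fg$, and let $\bar G$ be the adjoint group of $\bar\fg:=\fg/\fr$, which is semisimple without compact factors. The image $\bar\Gamma$ of $\Gamma$ in $\bar G$ is a lattice, and the map $X\to\bar X:=\bar G/\bar\Gamma$ is proper.
\end{itemize}

We will use three elementary remarks. First, since stabilizers are countable, a connected subgroup which has an orbit inside an orbit of a closed subgroup $H$ is contained in $H$. Second, if $\gamma\in\Gamma$ normalizes $H\in\cH$, it preserves the lattice $H\cap\Gamma$, so that $\gamma p_H=\pm p_H$. Third, if $u(U)\Gamma$ is dense in $G$, then
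\begin{equation}\label{eq:normal}
u(U)\text{ fixes some }v\in\Gamma p_H\quad\Longrightarrow\quad H\text{ is normal in }G\,.
\end{equation}
Indeed, $\Gamma u(U)$ is dense as well, so the connected set $Gv$ lies in the closed discrete set $\Gamma v$.

\begin{lemma}\label{lem:quotient}
Assume that $u(U)\Gamma$ is dense. Let $W$ be a normal subgroup of $G$ generated by unipotent one-parameter subgroups, and write $\overline{W\Gamma}=K\Gamma$ with $K\in\cH$. Then $K$ is normal, and $X_W:=G/K\Gamma$ is the quotient of $G/K$ by a lattice. For bounded continuous $f$ on $X$, the function $f_W(g\Gamma):=(g\mu_K)(f)$ descends to a bounded continuous function on $X_W$, and $\lambda(f)=\lambda(f_W)$ for every $W$-invariant probability measure $\lambda$.
\end{lemma}

\begin{proof}
The set $K\Gamma$ is a closed subgroup with identity component $K$. Hence $\Gamma$ normalizes $K$, and $g\Gamma\mapsto\pm gp_K$ is a continuous equivariant map on $X$. A vector which is recurrent up to sign under a unipotent linear map is fixed by it. By Poincar\'e recurrence each $u(y)$ therefore fixes $gp_K$ for almost all $g$, hence for all $g$. By \eqref{eq:normal}, $K$ is normal. The group $K\Gamma/K$ is discrete and has finite covolume. Finally $\overline{Wg\Gamma}=gK\Gamma$, so by (F1) the ergodic $W$-invariant measures are the measures $g\mu_K$. The last assertion follows by ergodic decomposition.
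\end{proof}

Following \cite{KM}, a function $h$ is \emph{$(C,\alpha)$-good} on an open subset of $\R^k$ if, for every ball $B$ in that set and every $\epsilon>0$,
$$
\big|\{\theta\in B: |h(\theta)|<\epsilon\sup\nolimits_B|h|\}\big|\leq C\epsilon^\alpha|B|\,.
$$
This property passes to maxima of absolute values. If $\mathcal F$ is a finite dimensional space of analytic functions on a connected open set, then every point has a neighborhood on which all elements of $\mathcal F$ are good with the same constants (\cite{KM}, Lemma 3.1 and Proposition 3.4). Given an open ball $B_0$, we call a ball \emph{large} if it has its center in $B_0$ and the same radius as $B_0$. The next lemma is the usual covering argument of the linearization method.

\begin{lemma}\label{lem:cover}
Let $(h_i)$ be a countable family of non-negative continuous functions, $(C,\alpha)$-good on $3B_0$, such that $\sup_B h_i\geq1$ for all $i$ and all large balls $B$. For $0<\epsilon<1$, let $E$ be the set of points of $B_0$ at which one of the $h_i$ is less than $\epsilon$ and all the others are at least $1$. Then $|E|\leq C'\epsilon^\alpha|B_0|$, where $C'$ depends only on $C$ and $k$.
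\end{lemma}

\begin{proof}
Let $\theta\in E$, with $h_i(\theta)<\epsilon$. Let $B_\theta$ be the biggest open ball centered at $\theta$, of radius at most that of $B_0$, on which $h_i<1$. Then $\sup_{B_\theta}h_i=1$. At every point of $E\cap B_\theta$ the small function must be $h_i$, so $|E\cap B_\theta|\leq C\epsilon^\alpha|B_\theta|$. All the $B_\theta$ lie in $2B_0$, and the Besicovitch covering theorem gives the result.
\end{proof}

We prove a more precise statement than the one in Theorem~\ref{thm:all}, which we will need in \S\ref{sec:density}.

\begin{proposition}\label{prop:main}
For every unipotent action of $U$ and every $x\in X$ there is a countable set $\Xi$ of non-zero homogeneous characters with the following property. Let $\nu$ be an analytic measure on $S$. If no element of $\Xi$ is constant on $S$, and every polynomial vanishing on $S$ vanishes at the identity, then $\nu_{r,x}\to\mu_x$.
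\end{proposition}

\begin{proof}
By (F1) we may assume that $x$ is the identity coset and that its orbit is dense, so that $\mu_x$ is the Haar measure $m$. We argue by induction on $\dim G$, the case $\dim G=0$ being trivial.

\smallskip
\emph{The set $\Xi$.} We identify characters with linear forms on $\fu$ vanishing on $[\fu,\fu]$. Each character is a sum $\chi=\sum_w\chi_w$ of homogeneous ones. The kernel of $du$ is a proper ideal of the nilpotent algebra $\fu$, so some character $\chi^0\neq0$ vanishes on it.

Let $H\in\cH$ and let $v\in\Gamma p_H$ be a vector not fixed by $u(U)$. Let $V_0$ be the span of $u(U)v$, and let $V_1=\fu V_0$ and $V_2=\fu V_1$. By Engel's theorem $V_0=\R v\oplus V_1$ and $V_1=\fu v+V_2\neq V_2$. Choose a linear form $\ell$ which vanishes on $v$ and on $V_2$ but not on $V_1$. Since $\ell(u(\exp Y)v)=\ell(Yv)$, the function
\begin{equation}\label{eq:chi}
\chi^v(y):=\ell\big(u(y)v\big)
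\end{equation}
is a non-zero character.

Let $\Xi$ consist of the non-zero homogeneous components of $\chi^0$ and of all the $\chi^v$, together with the sets given by the induction hypothesis for the spaces $G/K\Gamma$, where $K\in\cH$ is normal and non-trivial. This set is countable.

\smallskip
\emph{Two estimates.} Let $\phi:\Omega\to U$ parametrize $S$, and put $\Theta_r(\theta):=u(\rho_r\phi(\theta))$. Let $\eta_{j,w}(\theta)$ be the component in $\fu_w$ of $\partial_j\phi(\theta)\,\phi(\theta)^{-1}$. Then
\begin{equation}\label{eq:derivative}
\partial_j\Theta_r(\theta)\,\Theta_r(\theta)^{-1}=\sum_w r^w\,du\big(\eta_{j,w}(\theta)\big)\,.
\end{equation}
If all the functions $du(\eta_{j,w})$ vanished, we would have $\partial_j(\chi^0_w\circ\phi)=\chi^0(\eta_{j,w})=0$ for all $j$ and $w$, contrary to the hypothesis. Fix $j$ for which they do not all vanish. Let $w_0$ be the largest weight such that $\xi:=du(\eta_{j,w_0})$ is not identically zero.

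The matrix coefficients of $u$ on $\bigwedge\fg$, and on its quotients, are polynomials of degree at most some $D$. We use supremum norms in fixed bases of these spaces. Let $\mathcal F$ be spanned by the functions $Q\circ\phi$, with $Q$ a polynomial of degree at most $D$, and by their products with the coordinates of $\xi$. Consider the balls $B_0$ such that $\mathcal F$ is uniformly good on a neighborhood of the closure of $3^kB_0$ in $\Omega$. Their indicator functions span a dense subspace of $L^1(\Omega)$. We may therefore assume that $\nu$ is the image of the normalized Lebesgue measure on one such ball. Our first estimate is then that, for all $r$ and $v$, the coordinates of $\Theta_rv$ and of $\xi\wedge\Theta_rv$ are $(C,\alpha)$-good on $3^kB_0$.

If $Q\circ\phi$ vanishes on a ball $B$, then $Q$ vanishes on $S$, so $Q(e)=0$. By finite dimensionality, $|Q(e)|\leq C_1\sup_B|Q\circ\phi|$ whenever $\deg Q\leq D$. One constant serves for all large balls, since each of them contains one of finitely many fixed balls. Applying this to the coordinates of $y\mapsto u(\rho_ry)v$, we obtain the second estimate:
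\begin{equation}\label{eq:lower}
\Vert v\Vert\leq C_1\sup_{\theta\in B}\Vert\Theta_r(\theta)v\Vert\qquad\text{for all } r,\ v \text{ and all large balls }B\,.
\end{equation}
This is the only use of the hypothesis on polynomials.

\smallskip
\emph{Tightness.} We claim that the family $(\nu_{r,x})_{r>0}$ is tight. By (F3) it suffices to prove this in $\bar X$. A finite cover of $\bar X$ is a product of irreducible quotients $G_i/\Gamma_i$, and it suffices to treat each non-compact factor.

Suppose that $G_i$ has real rank at least two. By the arithmeticity theorem \cite{Mar}, $\Gamma_i$ preserves a lattice $\Lambda\subset\fg_i$, and $g\Gamma_i\mapsto\Ad(g)\Lambda$ is a proper map to a space of lattices of fixed covolume. For non-zero $v\in\bigwedge\Lambda$ the function $\Vert\Theta_rv\Vert$ is $(C,\alpha)$-good on $3^kB_0$. By \eqref{eq:lower} its supremum on $B_0$ is bounded below, independently of $r$ and $v$. Under these two conditions, Theorem 5.2 of \cite{KM} states that the set of $\theta\in B_0$ for which $\Theta_r(\theta)\Lambda$ has a non-zero vector shorter than $\epsilon$ has measure $O(\epsilon^\alpha)$, uniformly in $r$. Tightness follows from Mahler's criterion.

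Suppose that $G_i$ has real rank one. By the structure of the cusps \cite{GR} (see also \cite{Da}), there are a closed discrete $\Gamma_i$-invariant set $\Sigma$ of non-zero vectors in $\bigwedge\fg_i$ and a number $\epsilon_0>0$ with two properties. For each $g$, at most one $v\in\Sigma$, up to sign, satisfies $\Vert gv\Vert<\epsilon_0$. For each $\epsilon>0$, the points $g\Gamma_i$ with $\Vert gv\Vert\geq\epsilon$ for all $v\in\Sigma$ form a compact set. Decrease $\epsilon_0$ so that $C_1\epsilon_0\leq\min_\Sigma\Vert v\Vert$. By \eqref{eq:lower}, Lemma~\ref{lem:cover} applies to the functions $\Vert\Theta_rv\Vert/\epsilon_0$, with $v$ taken up to sign, and gives tightness.

\smallskip
\emph{Invariance.} Let $r_n\to+\infty$, and let $\lambda_n$ be the image of the normalized Lebesgue measure on $B_0$ under $\theta\mapsto(\Theta_{r_n}(\theta)x,\theta)$. Along a subsequence, $\lambda_n$ converges to a probability measure $\lambda$ on $X\times B_0$. We must show that its first marginal is $m$. By \eqref{eq:derivative}, for each $t\in\R$ and uniformly on $B_0$,
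$$
\lim_{r\to+\infty}\Theta_r(\theta+tr^{-w_0}e_j)\,\Theta_r(\theta)^{-1}=\exp(t\xi(\theta))\,,
$$
where $e_j$ is the $j$-th coordinate vector. Hence $\lambda$ is invariant under the maps $(z,\theta)\mapsto(\exp(t\xi(\theta))z,\theta)$. For almost every $\theta$, the conditional measure $\lambda_\theta$ on $X$ is thus invariant under the unipotent group $W_\theta:=\exp(\R\xi(\theta))$. Let $W\neq\{e\}$ be the normal subgroup generated by all the $W_\theta$.

\smallskip
\emph{Linearization.} For $H\in\cH$ let
$$
\cN_H:=\{(g\Gamma,\theta)\,:\,\xi(\theta)\wedge v=0\text{ for some }v\in g\Gamma p_H\}\,.
$$
We claim that $\lambda(\cN_H)=0$ whenever $H$ does not contain $W$. Otherwise, let $H$ be a counterexample of minimal dimension.

Suppose that $\xi(\theta)\wedge g\gamma_ip_H=0$ for $i=1,2$, with $\gamma_1p_H\neq\pm\gamma_2p_H$. The two groups $\gamma_iH\gamma_i^{-1}$ are then distinct, and both contain $g^{-1}W_\theta g$. They therefore contain the group $H'\in\cH$ for which $\overline{W_\theta g\Gamma}=gH'\Gamma$. Thus $(g\Gamma,\theta)\in\cN_{H'}$, where $\dim H'<\dim H$ and $H'\not\supset W$. By minimality such points form a null set. It follows that there are a number $T_0$ and a compact set $\mathcal C$ with $\lambda(\mathcal C)>0$, at each point of which the equation $\xi(\theta)\wedge v=0$ has exactly one solution in $g\Gamma p_H$ up to sign, of norm less than $T_0$.

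Choose $\epsilon\in(0,1)$ with $C'\epsilon^\alpha<\lambda(\mathcal C)$, and let $T=T_0/\epsilon$. For $\delta>0$ put
$$
\Delta(v,\theta):=\max\big(\Vert v\Vert/T,\ \Vert\xi(\theta)\wedge v\Vert/\delta\big)\,.
$$
By (F2), at each point of $\mathcal C$ only finitely many vectors of $g\Gamma p_H$ have norm at most $2T$. By continuity and compactness we can thus fix $\delta$ and an open set $O\supset\mathcal C$, at each point of which at most one $v\in g\Gamma p_H$, up to sign, satisfies $\Delta(v,\theta)<1$. The points of $O$ at which some $v$ satisfies $\Delta(v,\theta)<\epsilon$ form an open set $O'\supset\mathcal C$. Hence $\lambda_n(O')>C'\epsilon^\alpha$ for all large $n$.

The functions $\theta\mapsto\Delta(\Theta_{r_n}(\theta)v,\theta)$, with $v\in\Gamma p_H$ taken up to sign, are $(C,\alpha)$-good, and they violate the conclusion of Lemma~\ref{lem:cover}. So there are vectors $v_n\in\Gamma p_H$ and large balls $B_n$ such that
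$$
\sup_{\theta\in B_n}\Vert\Theta_{r_n}(\theta)v_n\Vert\leq T\,.
$$
By \eqref{eq:lower} the $v_n$ are bounded. Along a subsequence, $v_n=v$ is constant and the $B_n$ contain a fixed ball $B$. If $v$ were not fixed by $u(U)$, then by \eqref{eq:chi} the sums $\sum_w r_n^w\chi^v_w(\phi(\theta))$ would be bounded for each $\theta\in B$. All the $\chi_w^v\circ\phi$ would vanish on $B$, hence on $\Omega$, contrary to the hypothesis.

So $v$ is fixed, and $H$ is normal by \eqref{eq:normal}. The set $\cN_H$ is then defined by the condition that $\xi(\theta)$ belong to the Lie algebra of $H$. This condition holds on a set of positive measure, hence everywhere by analyticity. Therefore $W\subset H$, a contradiction which proves the claim.

\smallskip
\emph{Conclusion.} By (F1), each ergodic component of $\lambda_\theta$ has the form $g\mu_H$ with $W_\theta\subset gHg^{-1}$, and is carried by the slice of $\cN_H$ over $\theta$. By the claim, for almost every $\theta$ almost every component has $H\supset W$. Since $W$ is normal, the first marginal $\lambda'$ of $\lambda$ is $W$-invariant. By the induction hypothesis, $\lambda'$ projects to the Haar measure of $X_W$. Lemma~\ref{lem:quotient} now gives $\lambda'(f)=\lambda'(f_W)=m(f_W)=m(f)$ for all $f\in C_c(X)$.
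\end{proof}

\section{Equidistribution along almost all radii}\label{sec:density}

Here we derive Theorem~\ref{thm:density} from Proposition~\ref{prop:main}.

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Assume (2). Let $\Xi$ be given by Proposition~\ref{prop:main} for the action of $U\times U$ on $X\times X$ and the point $(x,x)$, whose homogeneous measure is $\mu_x\otimes\mu_x$. Each $\chi\in\Xi$ has the form $\chi_1(y)+\chi_2(y')$, where $\chi_1,\chi_2$ are homogeneous and not both zero. By Fubini's theorem, for $\nu\otimes\nu$-almost every $(y,y')$ we have $\chi(y,y')\neq0$ for all $\chi\in\Xi$.

For such a pair consider the analytic curve $\phi(s)=(\rho_sy,\rho_sy')$, $0<s<1$. None of the functions $\chi(\phi(s))=s^w\chi(y,y')$ is constant. Moreover $\phi(s)$ tends to the identity as $s\to0$, so every polynomial vanishing on the curve vanishes there. Let $f$ be a real bounded continuous function with $\mu_x(f)=0$. The proposition gives
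$$
\lim_{R\to+\infty}\frac1R\int_0^R f\big(u(\rho_ry)x\big)\,f\big(u(\rho_ry')x\big)\,dr=0\,.
$$
Integrating with respect to $\nu\otimes\nu$, we find that $\frac1R\int_0^R\nu_{r,x}(f)^2dr\to0$.

Let $(f_i)$ be dense in the unit ball of $C_0(X)$, and put
$$
b(r):=\sum_{i\geq1}2^{-i}|\nu_{r,x}(f_i)-\mu_x(f_i)|^2\,,\qquad
b^*(R):=\frac1R+\sup_{R'\geq R}\frac1{R'}\int_0^{R'}b(r)\,dr\,.
$$
The function $b^*$ decreases to zero. By Markov's inequality the set
\begin{equation}\label{eq:Z}
Z:=\{r\,:\,b(r)>b^*(r)^{1/2}\}
\end{equation}
satisfies $|Z\cap[0,R]|\leq b^*(R)^{1/2}R$. Outside $Z$ we have $b(r)\to0$, which proves (1).

Conversely, let $\chi\neq0$ be a homogeneous character of weight $w$ such that $\chi_*\nu$ has an atom. Take $X=\R/\Z$, $u=\chi$, $x=0$ and $f(t)=e^{2\pi it}$, so that $\mu_x(f)=0$. For $t\neq0$ the mean of $e^{2\pi ir^wt}$ over $r\in[0,R]$ tends to zero. Hence the mean of $|\nu_{r,x}(f)|^2$ tends to the sum of the squared masses of the atoms of $\chi_*\nu$. This sum is positive, so (1) fails.
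\end{proof}

\section{Integer points on almost all spheres}\label{sec:integer}

We now prove Theorem~\ref{thm:integer} and Corollary~\ref{cor:integer}. Throughout, $U=\R^d$, the point $x$ is the identity coset and has dense orbit, and $m$ is the Haar probability measure on $X$.

For a real Lie algebra $\fl$, let $\fl^+$ be the subalgebra generated by all subalgebras isomorphic to $\mathfrak{sl}(2,\R)$. It is an ideal, and $(\fl^+)^+=\fl^+$. A homomorphism $\fl_1\to\fl_2$ maps $\fl_1^+$ into $\fl_2^+$. A surjective one maps $\fl_1^+$ onto $\fl_2^+$, by Levi's theorem. We have $\fl^+=0$ exactly when $\fl$ is amenable, and $\fl^+=\fl$ if $\fl$ is semisimple without compact factors. For a Lie subgroup $L$ of an ambient group, the connected subgroup $L^+$ with Lie algebra $\fl^+$ is generated by unipotent one-parameter subgroups of the ambient group. In the notation of Lemma~\ref{lem:quotient}, $X_{\rm nil}=X_{G^+}$ and $f_{\rm nil}=f_{G^+}$.

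\begin{lemma}\label{lem:nil}
The space $X_{\rm nil}$ is the quotient of a nilpotent factor group of $G$ by a lattice.
\end{lemma}

\begin{proof}
Write $X_{\rm nil}=G'/\Gamma'$ as in Lemma~\ref{lem:quotient}. The Levi factor of $\fg'$ is compact. So every $\operatorname{ad}$-nilpotent element of $\fg'$ lies in the radical, and hence in the nilradical. The image of $u$ thus lies in the nilradical $N'$ of $G'$, and $N'\Gamma'$ is dense. By Auslander's theorem (\cite{Rag}, Theorem 8.24), the closure of the image of $\Gamma'$ in $G'/N'$ has solvable identity component, so $G'$ is solvable. By Mostow's theorem (\cite{Rag}, Theorem 3.3), $N'\Gamma'$ is then closed. Hence $G'=N'$.
\end{proof}

We use the theorem of Mozes and Shah in the following form.

\begin{itemize}
\item[(F4)] (\cite{MS}, Theorem 1.1 and its corollaries.) Let $\eta_i$ be probability measures on a quotient of a connected Lie group by a lattice, each invariant and ergodic for a group generated by unipotent one-parameter subgroups. If $\eta_i$ converges to a probability measure $\eta$, then $\eta$ has the form $g\mu_H$ with $H\in\cH$, and there are $g_i\to e$ such that $\supp\eta_i\subset g_i\supp\eta$ for large $i$. If the supports of the $\eta_i$ have a common point, then the sequence is tight and one can take $g_i=e$.
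\end{itemize}

For the last clause, note that in \cite{MS} the $g_i$ may be any elements tending to $e$ which move the common point to a generic point of $\eta_i$. They can thus be chosen to preserve $\eta_i$.

Fix a real $f\in C_c(X)$ with $|f|\leq1/2$, and let $F:=f-f_{\rm nil}$. By Lemma~\ref{lem:quotient}, $F$ has zero integral for every $G^+$-invariant probability measure. For orthogonal matrices $A$ and $B$, let $L_{A,B}\subset G\times G$ be the connected group, given by (F1), for which
$$
\overline{\{(u(Ay)x,u(By)x):y\in\R^d\}}=L_{A,B}\,(x,x)\,.
$$
Let $\kappa(A,B)\leq1$ be the supremum of $|\eta(F\otimes F)|$ over all $L_{A,B}^+$-invariant probability measures $\eta$ on this orbit.

We write $\E_R$ for the average over the $n\in\Z^d$ with $0<|n|\leq R$, and $M(c)$ for the mean of a periodic function $c$. The number $\kappa(A,B)$ bounds correlations along all residue classes at once.

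\begin{lemma}\label{lem:classes}
For every periodic function $c:\Z^d\to[0,+\infty)$ and every continuous function $\psi$ on the unit sphere with $|\psi|\leq1$,
$$
\limsup_{R\to+\infty}\big|\E_R\,c(n)\,\psi(n/|n|)\,F(u(An)x)\,F(u(Bn)x)\big|\leq\kappa(A,B)\,M(c)\,.
$$
\end{lemma}

\begin{proof}
Put $v(y)=(u(Ay),u(By))$ and $L=L_{A,B}$, and let $q\Z^d$ be a group of periods of $c$. The map $y\mapsto(v(y),y)$ defines a unipotent action on $X\times X\times(\R^d/q\Z^d)$. Let $\tilde\mu$ be the homogeneous measure on the orbit closure of $(x,x,0)$, and let $\tilde L\subset L\times\R^d$ be its connected group. Since the torus is compact, this closure projects onto $L(x,x)$. Hence $\tilde L$ projects onto $L$, and $\tilde L^+=L^+\times\{0\}$. So the conditional measures of $\tilde\mu$ over the torus are $L^+$-invariant measures on $L(x,x)$. The same holds for their translates by elements of $L$, because $L^+$ is normal in $L$.

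Let $\beta\geq0$ be a continuous function on $\R^d$ with compact support and integral one. For $z\in X\times X$ and $t\in\R^d$ put
$$
\Phi(z,t):=\sum_{n\in\Z^d}c(n)\,\beta(t-n)\,(F\otimes F)\big(v(n-t)z\big)\,.
$$
This function is bounded, continuous and $q\Z^d$-periodic in $t$. As $\tilde\mu$ projects to the Haar measure of the torus, $|\tilde\mu(\Phi)|\leq\kappa(A,B)M(c)$. On the other hand,
$$
\Phi\big(v(y)(x,x),y\big)=\sum_{n\in\Z^d}c(n)\,\beta(y-n)\,F(u(An)x)\,F(u(Bn)x)\,.
$$
The average in the statement therefore differs by $o(1)$ from the average of $\psi(y/|y|)\Phi(v(y)(x,x),y)$ over the ball of radius $R$ in $\R^d$. By Proposition~\ref{prop:main}, applied to absolutely continuous measures on $\R^d$, the latter tends to $\tilde\mu(\Phi)$ times the mean of $\psi$.
\end{proof}

The main step is to show that $\kappa(A,B)$ is small unless the pair $(A,B)$ satisfies one of finitely many linear relations.

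\begin{lemma}\label{lem:joinings}
For every $\epsilon>0$ there is a finite set $\cE$ of non-zero pairs $(a,b)\in\R^d\times\R^d$ such that $\kappa(A,B)\leq\epsilon$ whenever $A^{t}a\neq B^{t}b$ for all $(a,b)\in\cE$.
\end{lemma}

\begin{proof}
Let $H\neq G\times G$ belong to the class $\cH$ of $X\times X$. The orbit of $(x,x)$ under $u(\R^d)\times u(\R^d)$ is dense. So the pairs $(y,y')$ for which $(du(y),du(y'))$ is tangent to $H$ form a proper subspace of $\R^{2d}$. Choose $(a_H,b_H)\neq0$ such that $a_H\cdot y=b_H\cdot y'$ on this subspace. If $L_{A,B}\subset H$, then $A^ta_H=B^tb_H$.

Suppose that the lemma fails. There are only countably many $H$, so we can find pairs $(A_i,B_i)$ with $\kappa(A_i,B_i)>\epsilon$, such that each $H$ as above contains $L_i:=L_{A_i,B_i}$ for only finitely many $i$. By (F4), applied with the common point $(x,x)$,
\begin{equation}\label{eq:product}
\mu_{L_i}\to m\otimes m\,.
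\end{equation}
Choose an ergodic $L_i^+$-invariant probability measure $\eta_i$ on $L_i(x,x)$ with $|\eta_i(F\otimes F)|>\epsilon$.

Each marginal of $\mu_{L_i}$ is ergodic for $u(\R^d)$ and has full support, so it equals $m$ by (F1). Hence $\fl_i$ projects onto both factors of $\fg\times\fg$, and its image $\bar\fl_i$ projects onto both factors of $\bar\fg\times\bar\fg$. The kernel of the first projection on $\bar\fl_i$ is an ideal of the second factor. Thus $\bar\fl_i$ is semisimple without compact factors, and $L_i^+$ and $L_i$ have the same image in $\bar G\times\bar G$.

A single orbit carries at most one invariant probability measure, so $\eta_i$ and $\mu_{L_i}$ have the same projection to $\bar X\times\bar X$. By \eqref{eq:product} and (F3), a subsequence of $(\eta_i)$ converges to a probability measure $\eta$ which projects to the Haar measure of $\bar X\times\bar X$.

By (F4), $\eta$ is the invariant measure on an orbit of a connected group whose Lie algebra $\fm$ contains a conjugate of $\fl_i^+$ for large $i$. Since $\eta$ projects to the Haar measure, $\fm$ maps onto $\bar\fg\times\bar\fg$. The second projection of $\fl_i^+$ is the ideal $\fg^+$, so that of $\fm$ contains $\fg^+$. Therefore
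$$
\mathfrak a:=\{Y\in\fg^+:(0,Y)\in\fm\}
$$
is an ideal of $\fg^+$.

We claim that $\mathfrak a=\fg^+$. The subalgebra $\mathfrak k:=\fm\cap(\fr\times\fg)$ maps onto $0\times\bar\fg$, hence so does $\mathfrak k^+$. But $\mathfrak k^+\subset\fr^+\times\fg^+=0\times\fg^+$. Thus $\mathfrak a$ maps onto $\bar\fg$, and $\fg^+/\mathfrak a$ is a quotient of the amenable algebra $\fg^+\cap\fr$. It follows that $\fg^+/\mathfrak a=(\fg^+/\mathfrak a)^+=0$, as claimed.

The conditional measures of $\eta$ over the first coordinate are consequently $G^+$-invariant, and so $\eta(F\otimes F)=0$. This contradicts the choice of the $\eta_i$.
\end{proof}

We next construct permutations of the integer spheres which mostly avoid any given linear relation. Let $\mathcal P$ be a finite set of primes $p\equiv1\pmod 4$, and write each as $p=\pi\bar\pi$ in $\Z[i]$. If $p$ divides $|z|^2$ exactly once, then exactly one of $\pi,\bar\pi$ divides $z\in\Z[i]$, and we let $\tau_pz$ be obtained by replacing that factor with its conjugate. Otherwise we let $\tau_pz=z$. The $\tau_p$ are commuting involutions which preserve $|z|$.

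For $I\subset\mathcal P$ let $\tau_I=\prod_{p\in I}\tau_p$. Then $\tau_Iz=\zeta_I(z)z$, where $\zeta_I(z)$ is a product of factors $(\pi/\bar\pi)^{\pm1}$ which depends only on $z$ modulo $Q:=\prod_{p\in\mathcal P}p^2$. Let $k(z)$ be the number of $p\in\mathcal P$ which divide $|z|^2$ exactly once. If $I$ is chosen uniformly at random, then by unique factorization $\zeta_I(z)$ takes each of its values with probability $2^{-k(z)}$. A prime $p\in\mathcal P$ divides $|z|^2$ exactly once on a set of density $2p^{-1}(1-p^{-1})^2$. By the Chinese remainder theorem,
$$
\vartheta:=M(2^{-k})=\prod_{p\in\mathcal P}\Big(1-\frac1p\Big(1-\frac1p\Big)^2\Big)\,.
$$
This number can be made arbitrarily small by enlarging $\mathcal P$.

For $1\leq j<d$ let $\tau_I^{(j)}$ act on $\Z^d$ through $z=n_j+in_{j+1}$, leaving the other coordinates fixed. For $\omega=(I_1,\dots,I_{d-1})$ put
$$
T_\omega:=\tau^{(d-1)}_{I_{d-1}}\circ\dots\circ\tau^{(1)}_{I_1}\,.
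$$
This map permutes the integer points of each sphere centered at the origin. We have $T_\omega n=A_\omega(n)n$, where $A_\omega(n)=A_{d-1}\cdots A_1$ and $A_j$ is the plane rotation used at the $j$-th step. Since each $QA_j$ is integral, $A_\omega(n)$ depends only on $\omega$ and on $n$ modulo $Q^d$. Let $\omega,\omega'$ be independent and uniformly distributed, and put
$$
c_{A,B}(n):=\operatorname{Prob}\big(A_\omega(n)=A,\ A_{\omega'}(n)=B\big)\,.
$$
These functions are periodic, only finitely many are non-zero, and their sum is $1$.

\begin{lemma}\label{lem:rotations}
For every non-zero pair $(a,b)$, the sum of $M(c_{A,B})$ over all $(A,B)$ with $A^ta=B^tb$ is at most $\vartheta$.
\end{lemma}

\begin{proof}
By symmetry we may assume that $a\neq0$. Let $j<d$ be the largest index with $(a_j,a_{j+1})\neq0$. The later rotations fix $a$, so $A_\omega(n)^ta=A_1^t\cdots A_j^ta$. Fix $n$, $\omega'$ and $I_1,\dots,I_{j-1}$. The equation $A_\omega(n)^ta=A_{\omega'}(n)^tb$ then determines $A_j^ta$, hence the plane rotation $A_j$. It therefore holds with probability at most $2^{-k(n'_j+in'_{j+1})}$, where $n'$ is the image of $n$ after the first $j-1$ steps. The map $n\mapsto n'$ permutes the integer points of every ball centered at the origin, so the mean of this bound over $n$ equals $\vartheta$.
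\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integer}]
Let $\psi$ be real with $|\psi|\leq1$. Put $h(n)=\psi(n/|n|)F(u(n)x)$, and let $\mathcal A(N)$ be the average of $h$ over $\{|n|^2=N\}$. Let $\tilde h(n)$ be the expectation of $h(T_\omega n)$. The function $\tilde h$ has the same spherical averages as $h$. By the Cauchy--Schwarz inequality on each sphere,
\begin{align*}
\E_R\,\mathcal A(|n|^2)^2&\leq\E_R\,\tilde h(n)^2\\
&=\sum_{A,B}\E_R\,c_{A,B}(n)\,\psi\Big(\frac{An}{|n|}\Big)\psi\Big(\frac{Bn}{|n|}\Big)F(u(An)x)\,F(u(Bn)x)\,.
\end{align*}
Given $\epsilon>0$, let $\cE$ be as in Lemma~\ref{lem:joinings}. Lemmas~\ref{lem:classes} and~\ref{lem:rotations} give
$$
\limsup_{R\to+\infty}\E_R\,\mathcal A(|n|^2)^2\leq\sum_{A,B}\kappa(A,B)\,M(c_{A,B})\leq\epsilon+|\cE|\,\vartheta\,.
$$
The set $\cE$ does not depend on $\mathcal P$. Letting first $\vartheta$ and then $\epsilon$ tend to zero, we obtain
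$$
\sum_{N\leq T}r_d(N)\,\mathcal A(N)^2=o(T^{d/2})\,.
$$
Apply this to a sequence of pairs $(f_i,\psi_i)$, uniformly dense among the pairs normalized as above, and put $b(N)=\sum_i2^{-i}\mathcal A_i(N)^2$. The construction \eqref{eq:Z}, with the weights $r_d(N)$ in place of Lebesgue measure, gives a negligible set outside which $b(N)\to0$. The theorem follows by approximation and linearity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:integer}]
We may assume that the orbit of $x$ is dense. If $G$ is perfect, then $X_{\rm nil}$ is a point by Lemma~\ref{lem:nil}. A nilmanifold of positive dimension has a non-trivial torus factor, whose characters are eigenfunctions. So $X_{\rm nil}$ is also a point if the action is weakly mixing. In both cases $f_{\rm nil}=m(f)$, and we apply Theorem~\ref{thm:integer} with $\psi=1$.
\end{proof}

Let us finally check that, for $d\geq3$, the integers with $r_d(N)>0$ in a negligible set have zero natural density. It is enough to know that the upper density of $\{N:0<r_d(N)<\epsilon N^{d/2-1}\}$ tends to zero with $\epsilon$. For $d\geq5$ this follows from the classical bound $r_d(N)\gg N^{d/2-1}$. For $d=4$, Jacobi's formula shows that $r_4(N)$ is at least the odd part of $N$. For $d=3$ write $N=s^2N_0$ with $N_0$ squarefree. If $r_3(N)>0$, then Gauss's formula gives $r_3(N)\geq r_3(N_0)\gg\sqrt{N_0}\,L(1,\chi)$, where $\chi$ is the quadratic character of $\mathbb Q(\sqrt{-N_0})$. The integers with $s>s_0$ have upper density $O(1/s_0)$. The upper density of the fundamental discriminants with $L(1,\chi)<\delta$ tends to zero with $\delta$ (\cite{GS}, Theorem 1). This gives the assertion.

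\section{Escape of mass along exceptional radii}\label{sec:escape}

It remains to prove Theorem~\ref{thm:escape} and the necessity of the conditions in Theorem~\ref{thm:all}. We use a Baire category argument of Liouville type.

\begin{proof}[Proof of Theorem~\ref{thm:escape}]
Normalize $P(e)=1$. Give weight $w$ to the coordinates on $\fu_w$. Let $V$ be the finite dimensional space of polynomials whose weighted degree is at most that of $P$, and put
$$
\big(u(y)Q\big)(h):=Q(hy)\,,\qquad Q\in V\,.
$$
Since the $\rho_r$ are automorphisms, $u(y)Q-Q$ is zero or has smaller weighted degree than $Q$. Thus $u:U\to\SL(V)$ is a unipotent representation. It is non-trivial because $P$ is not constant. Let $X$ be the space of lattices of covolume one in $V$.

The polynomials $P_R:=P\circ\rho_{1/R}$ converge in $V$ to the constant $1$ as $R\to+\infty$. On the other hand,
$$
\big(u(\rho_ry)P_R\big)(h)=P\big(\rho_{1/R}(h)\,\rho_{r/R}(y)\big)\,.
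$$
Let $J_R:=[(1-\varepsilon(R))R,R]$. Since $P$ vanishes on $K$, it follows that
\begin{equation}\label{eq:short}
\lim_{R\to+\infty}\ \max_{y\in K,\ r\in J_R}\Vert u(\rho_ry)P_R\Vert=0\,.
\end{equation}
Let $O_j$ be the set of lattices which contain a vector $v\neq0$ such that, for some $R>j$,
$$
\max_{y\in K,\ r\in J_R}\Vert u(\rho_ry)v\Vert<1/j\,.
$$
This set is open, and we claim that it is dense. The directions of the vectors of any lattice are dense, so an arbitrarily small rotation produces a lattice $x_0$ which contains a non-zero constant polynomial $c$. Choose $g_R\in\SL(V)$, tending to the identity, with $g_R1=P_R$. The lattice $g_Rx_0$ tends to $x_0$ and contains $cP_R$. By \eqref{eq:short} it lies in $O_j$ for large $R$, which proves the claim.

By Moore's ergodicity theorem, the points with dense $u(U)$-orbit form a dense $G_\delta$ set. By Baire's theorem this set meets $\bigcap_jO_j$. Any point of the intersection has the required property, by Mahler's criterion.
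\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Proposition~\ref{prop:main} shows that (2) implies (1). If $S$ lies in a hyperplane, then (1) fails by Theorem~\ref{thm:density}. If a polynomial $P$ vanishes on $S$ but not at the identity, apply Theorem~\ref{thm:escape} to a compact set $K\subset S$ with $\nu(K)>0$. Every weak* limit of $\nu_{R_j,x}$ then has mass at most $1-\nu(K)$, so (1) fails again.
\end{proof}

\end{document}
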